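# Soliton resolution for KdV with arbitrary $H^{-1}$ data, and Lipschitz stability of multisolitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of the Korteweg–de Vries equation with data in $H^s(\mathbb R)$, $-1\le s\le1$, resolves into solitons, one for each negative eigenvalue of the associated Schrödinger operator. No smallness, weighted decay or spectral hypothesis is made, and there may be infinitely many solitons. The remainder tends to zero in uniformly local $H^s$ on the whole line, and in $H^s(x>vt)$ for every $v>0$. We also prove a linear orbital stability estimate for multisolitons in $H^s$, $-1\le s\le0$, uniformly through all collisions.

## 1. Introduction

We study real solutions of
$$q_t=-q'''+6qq'.$$
The substitution $u=-3q$ gives the form $u_t+(u_{xx}+u^2)_x=0$ used in [AMV]. The solitons are $Q_\beta(x-4\beta^2t)$, where $Q_\beta(x)=-2\beta^2\operatorname{sech}^2(\beta x)$.

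### Previous results

Alejo, Muñoz and Vega [AMV] consider data within $\varepsilon$ in $L^2$ of a sum of $N$ solitons, ordered by speed and separated by a large distance $\ell$. They prove that the solution stays within $C(\varepsilon+e^{-\gamma\ell})$ of such a sum for $t\ge0$. They also prove asymptotic stability in $L^2(x>ct/10)$, where $c$ is the smallest speed. This extended the $H^1$ theorem of Martel, Merle and Tsai [MMT] and the one-soliton theorem of Merle and Vega [MV].

The strongest further results known to me are the following.

- Buckmaster and Koch [BK] proved orbital and asymptotic stability of a single soliton in $H^{-1}$.
- Killip and Vişan [KV2] proved orbital stability of multisolitons in $H^s$, $-1\le s\le1$, uniformly in the positions. Their compactness proof gives neither a rate nor asymptotic stability.
- Soliton resolution is known by inverse scattering for rapidly decaying data [ES, DVZ, GT]. Eckhardt [E] proved it for reflectionless integrable data.
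- For the Benjamin–Ono equation, resolution was recently proved for decaying data [GGM]; see also [PT]. Badreddine, Killip and Vişan [BKV] treated arbitrary $L^2$ data on bounded windows moving at constant speed. These works use an explicit solution formula for that equation.

### New results

For $q\in H^{-1}$, the operator $H_q=-\partial^2+q$ has essential spectrum $[0,\infty)$. Its negative eigenvalues $-\beta_1^2<-\beta_2^2<\cdots$ are simple and are conserved by the flow. Let $J\in\{0,1,\dots,\infty\}$ be their number. If $J<\infty$, put $\beta_{J+1}=0$.

Fix $\chi\in C_c^\infty(-2,2)$ with $\chi\ge0$ and $\chi=1$ on $[-1,1]$. Set
$$\|f\|_{H^s_{\rm ul}}=\sup_y\|\chi(\cdot-y)f\|_{H^s}.$$
We write $H^s(x>a)$ for the restriction norm.

**Theorem 1 (soliton resolution).** *Let $-1\le s\le1$, and let $q$ be the solution with arbitrary real data $q_0\in H^s(\mathbb R)$. Let $\phi_j(t)$ be a real normalized eigenfunction of $H_{q(t)}$ for $-\beta_j^2$. For finite $0\le N\le J$ put*
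$$x_j(t)=\int x\,\phi_j(t,x)^2dx,\qquad r_N(t)=q(t)-\sum_{j\le N}Q_{\beta_j}(\cdot-x_j(t)).$$
*Then $x_j\in C^1$, and as $t\to+\infty$:*

*(a) $\dot x_j(t)\to4\beta_j^2$, and $q(t,\cdot+x_j(t))\to Q_{\beta_j}$ in $H^s_{\rm loc}$;*

*(b) $\limsup\|r_N(t)\|_{H^s_{\rm ul}}\le C\beta_{N+1}^2$, with $C$ independent of $N$;*

*(c) $\|r_N(t)\|_{H^s(x>vt)}\to0$ for every $v>4\beta_{N+1}^2$.*

Take $N(t)=J$ if $J<\infty$, and otherwise let $N(t)\to\infty$ slowly enough. Then $r(t)=r_{N(t)}(t)$ satisfies
$$\|r(t)\|_{H^s_{\rm ul}}+\|r(t)\|_{H^s(x>vt)}\to0\qquad\text{for every }v>0.$$
In particular, $\|r(t)\|_{L^\infty(\mathbb R)}\to0$ when $s>1/2$. Negative times follow from the symmetry $q(-t,-x)$.

In general, conservation of mass prevents convergence in $L^2(\mathbb R)$. Also, $x_j(t)-4\beta_j^2t$ need not converge [MM].

Now fix $b_1>\dots>b_N>0$. Let $\mathcal M$ be the set of all $N$-soliton profiles with eigenvalues $-b_j^2$.

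**Theorem 2 (Lipschitz and asymptotic stability).** *Let $-1\le s\le0$. There are $\delta,C>0$, depending only on $s$ and $b$, such that if $d=\operatorname{dist}_{H^s}(q_0,\mathcal M)<\delta$, then*
$$\sup_{t\in\mathbb R}\operatorname{dist}_{H^s}(q(t),\mathcal M)\le Cd,\qquad \sum_{j\le N}|\beta_j-b_j|+4\beta_{N+1}^2\le Cd.$$
*Consequently $\|r_N(t)\|_{H^s(x>vt)}\to0$ for every $v>Cd$.*

For $y\in\mathbb R^N$ put $S_y=\sum_jQ_{b_j}(\cdot-y_j)$ and $\operatorname{gap}(y)=\min_j(y_j-y_{j+1})$.

**Corollary 3.** *Let $N\ge2$ and $-1\le s\le0$. There are $C,\gamma>0$ such that the following holds for small $\varepsilon$ and large $\ell$. If $\|q_0-S_{y^0}\|_{H^s}\le\varepsilon$ and $\operatorname{gap}(y^0)\ge\ell$, then Theorem 2 applies with $d\le C(\varepsilon+e^{-\gamma\ell})$, and for suitable $y(t)$,*
$$\sup_{t\ge0}\|q(t)-S_{y(t)}\|_{H^s}\le C(\varepsilon+e^{-\gamma\ell}).$$

The case $s=0$ of Corollary 3 contains the main theorem of [AMV]. Theorem 1 removes its closeness assumption altogether, reaches the well-posedness endpoint $H^{-1}$, and describes the solution on the whole line.

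### Method

The main step, Proposition 8, shows that every local limit of $q(t_n,\cdot+y_n)$ with $t_n\to\infty$ is reflectionless on $(0,\infty)$. This is a dynamical analogue of Remling's theorem on right limits [R1]. Remling raised the possibility of such a result for Toda flows [R2], and Kotani obtained one for special KdV data [Ko]. Our proof factors the Weyl solutions of the Lax pair in a local Hardy space and takes weak limits in a linear identity. It needs no information about embedded singular spectrum.

## 2. Preliminaries

### Quoted results

For $\kappa>0$ put
$$A_\kappa(q)=(\kappa^2-\partial^2)^{-1/2}q(\kappa^2-\partial^2)^{-1/2},\qquad [q]_\kappa^2=\int\frac{|\hat q(\xi)|^2}{\xi^2+4\kappa^2}d\xi .$$
For $\kappa>\beta_1$ put $\alpha(\kappa;q)=-\log\det_2(1+A_\kappa(q))$. When $\|A_\kappa\|_{\rm op}<1$, this equals $\sum_{m\ge2}\frac{(-1)^m}{m}\operatorname{tr}A_\kappa^m$.

**(F1)** [KV1] The flow on Schwartz space extends to a jointly continuous flow on $H^s$ for $s\ge-1$.

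**(F2)** [Ry, KVZ; see KV2, §§1–2] We have $\|A_\kappa(q)\|_{\rm HS}^2=\kappa^{-1}[q]_\kappa^2$. For $\kappa\ge\kappa_0(\|q_0\|_{H^{-1}})$, the quantity $\alpha(\kappa;q(t))$ is conserved and $[q(t)]_\kappa^2\le2[q_0]_\kappa^2$.

**(F3)** [GGKM, DT; see KV2, §2] For Schwartz solutions the system
$$-\psi''+q\psi=z\psi,\qquad \psi_t=-4\psi'''+6q\psi'+3q'\psi=(2q+4z)\psi'-q'\psi\tag{1}$$
is compatible. It is solved by the normalized eigenfunctions, and by the Jost solutions multiplied by $e^{\pm4ik^3t}$, where $z=k^2$.

The reciprocal transmission coefficient $a(k)$ is conserved, and $|a|\ge1$ on $\mathbb R\setminus\{0\}$. With $G(y)=\log\frac{1+y}{1-y}-2y\ge0$,
$$\alpha(\kappa;q)=\sum_jG(\beta_j/\kappa)+\frac1{\pi\kappa}\int_{\mathbb R}\frac{k^2\log|a(k)|}{k^2+\kappa^2}dk\qquad(\kappa>\beta_1).\tag{2}$$
The set $\mathcal M$ consists exactly of the Schwartz potentials with $|a|=1$ and negative eigenvalues $-b_1^2,\dots,-b_N^2$. It is bounded in $L^2$.

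**(F4)** (Crum transformations [DT, §3].) Let $q$ be Schwartz with ground state $\phi>0$ at $-\beta^2<0$. Then $\mathcal Dq=q-2(\log\phi)''$ is Schwartz. It has the same $|a|$ and the same eigenvalues except $-\beta^2$, and $1/\phi$ solves its Schrödinger equation at $-\beta^2$.

Conversely, let $p$ be Schwartz with $\inf\operatorname{spec}H_p>-\beta^2$. Let $f>0$ be a solution at $-\beta^2$ that grows at both ends. Then $q=p-2(\log f)''$ is Schwartz, has ground state $1/f$, and satisfies $\mathcal Dq=p$.

We also use standard facts about Hardy spaces and the Smirnov class [Du]. A Herglotz function $m:\mathbb C_+\to\mathbb C_+$ is outer on every half-disc. On bounded sets it satisfies
$$C^{-1}\operatorname{Im}z\le|m(z)|\le C/\operatorname{Im}z,\tag{3}$$
where $C$ is controlled by upper and lower bounds for $|m(i)|$.

### Equicontinuity

A bounded subset of $H^s$ is *equicontinuous* if $\int_{|\xi|>K}\langle\xi\rangle^{2s}|\hat f|^2\to0$ uniformly on it as $K\to\infty$. The next lemma follows the method of [KVZ, KV1].

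**Lemma 4.** *If $q_0\in H^s$ and $-1\le s\le1$, then $\{q(t):t\in\mathbb R\}$ is bounded and equicontinuous in $H^s$.*

*Proof.* For $s=-1$ this follows from (F2). For $-1<s<0$, combine (F2) with
$$\int_K^\infty[q]_\kappa^2\,\kappa^{2s+1}d\kappa\simeq\int(\xi^2+K^2)^s|\hat q|^2d\xi.\tag{4}$$

For $s\ge0$, the quantity $\Delta_\kappa=\|q\|_2^2-8\kappa^3\alpha$ is conserved. The series for $\alpha$ gives
$$\Delta_\kappa=\int\frac{\xi^2|\hat q|^2}{\xi^2+4\kappa^2}d\xi+O(\|A_\kappa\|_{\rm op}),\qquad \|A_\kappa\|_{\rm op}=O(\kappa^{-3/2}).$$
This settles $s=0$.

For $0<s<1$, integrate against $\kappa^{2s-1}d\kappa$ on $[K,\infty)$. The main term becomes comparable to $\int\xi^2(\xi^2+K^2)^{s-1}|\hat q|^2$. The error is integrable if $s<3/4$. For $s\ge3/4$ the orbit is therefore bounded in $L^\infty$, so $\|A_\kappa\|_{\rm op}=O(\kappa^{-2})$. This covers all $s<1$.

For $s=1$, conservation of $\mathcal E_1=\int q'^2+2q^3$ bounds the orbit in $H^1$. The kernel $e^{-\kappa|x-y|}/(2\kappa)$ of $(\kappa^2-\partial^2)^{-1}$ gives $\operatorname{tr}A_\kappa^3=\frac3{16\kappa^5}\int q^3+O(\kappa^{-6})$. The higher terms of $\alpha$ are $O(\kappa^{-7})$. Hence
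$$4\kappa^2\Delta_\kappa=\mathcal E_1-\int\frac{\xi^4|\hat q|^2}{\xi^2+4\kappa^2}d\xi+O(\kappa^{-1}),$$
so the last integral tends to zero uniformly in $t$. ∎

### Green's functions

By (F2), multiplication by $q\in H^{-1}$ is Hilbert–Schmidt from $H^1$ to $H^{-1}$, and
$$|\langle q,|f|^2\rangle|\le\tfrac12\|f'\|_2^2+C\|f\|_2^2,$$
with $C$ depending on $\|q\|_{H^{-1}}$. Thus $R(z;q)=(H_q-z)^{-1}:H^{-1}\to H^1$ is bounded in terms of $\|q\|_{H^{-1}}$, $|z|$ and $\operatorname{dist}(z,\operatorname{spec}H_q)$. By the resolvent identity it is Lipschitz in $(q,z)$ where these quantities are controlled.

In particular, approximation by Schwartz solutions shows that $\Sigma=\operatorname{spec}H_{q(t)}$ is independent of $t$.

Write $z=k^2$ with $\operatorname{Im}k>0$, and put $g(x,z;q)=(R(z;q)\delta_x)(x)$. This is a Herglotz function of $z$.

**Lemma 5.** *Let $q$ range over a bounded subset of $H^{-1}$, and $z$ over a compact subset of $\mathbb C\setminus[0,\infty)$. Assume either that $|\operatorname{Im}z|\ge c>0$, or that $z$ is real and $H_q-z\ge c>0$. Then $|g|$ is uniformly bounded below. Moreover, $g-\frac i{2k}$ and $\frac1g+2ik$ are bounded Lipschitz functions of $(q,z)$ with values in $H^1$.*

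*Proof.* As in [KV1],
$$\int f\,\Big(g-\frac i{2k}\Big)dx=-\operatorname{tr}\big(fR(z;q)\,qR(z;0)\big).$$
The Hilbert–Schmidt bounds for $f$ and $q$ give the assertion about $g-\frac i{2k}$ by duality.

For $u=R(z;q)\delta_x$ we have $\|u\|_{H^1}\gtrsim1$ and
$$\bar g=\|u'\|_2^2+\langle q,|u|^2\rangle-z\|u\|_2^2.$$
Either hypothesis gives $c\|u\|_2^2\le|g|$. Taking real parts then gives $\|u\|_{H^1}^2\lesssim|g|$. Finally, $\frac1g+2ik=2ik(g-\frac i{2k})/g$. ∎

### Weyl functions

Write $q=\sigma'+\sigma$, so that $\|\sigma\|_2=\|q\|_{H^{-1}}$, and put $\psi^{[1]}=\psi'-\sigma\psi$. For $Y=(\psi,\psi^{[1]})^T$, the Schrödinger equation becomes
$$Y'=\begin{pmatrix}\sigma&1\\ \sigma-\sigma^2-z&-\sigma\end{pmatrix}Y.\tag{5}$$
The usual Weyl theory applies [EGNT]. For nonreal $z$, let $f_\pm$ be the solutions that are square integrable at $\pm\infty$, with $f_\pm(0)=1$. Then $m_\pm=\pm f_\pm^{[1]}(0)$ are Herglotz, and
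$$g(x,z)=-\frac{f_+(x)f_-(x)}{m_++m_-}.$$

The values $m_\pm(z)$ depend continuously on $q\in H^{-1}$. Indeed, this is true of $f_\pm(\pm1)=(R\delta_0)(\pm1)/g(0,z)$ and of the fundamental matrix of (5). Moreover, the solution with $Y(0)=(0,1)^T$ cannot vanish at $\pm1$ for nonreal $z$.

Put $\mu_\pm(\lambda)=\operatorname{Im}m_\pm(\lambda+i0)$. The next proof is the argument of Deift and Killip [DK]; compare [Ry].

**Lemma 6.** *For $q\in H^{-1}$, $\log^-\mu_\pm\in L^1_{\rm loc}(0,\infty)$.*

*Proof.* Fix intervals $I\Subset I'\Subset(0,\infty)$. First let $q$ be Schwartz and lie in a bounded subset of $H^{-1}$. The Wronskian formula for $a$ gives
$$|a(\sqrt\lambda)|^{-2}=4\mu_+\mu_-|g(0,\lambda+i0)|^2\le4\mu_\pm|g(0,\lambda+i0)|.$$
By (2), $\int_{I'}\log|a(\sqrt\lambda)|\,d\lambda\le C$. Also $\int_{I'}\log^+|g|\le C$, because $|g|^{1/2}$ has the harmonic majorant $\sqrt2\operatorname{Re}\sqrt{-ig}$. Hence $\int_{I'}\log^-\mu_\pm\le C$.

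For $\lambda\in I$ and small $\epsilon$, the Poisson kernel $\mathcal P_\epsilon(\lambda-\cdot)$ has mass at least $1/2$ on $I'$. Jensen's inequality gives
$$\log^-\operatorname{Im}m_\pm(\lambda+i\epsilon)\le\log2+2\int_{I'}\mathcal P_\epsilon(\lambda-\lambda')\log^-\mu_\pm(\lambda')\,d\lambda'.$$
So $\int_I\log^-\operatorname{Im}m_\pm(\lambda+i\epsilon)\,d\lambda\le C$, uniformly in $\epsilon$. This bound passes to general $q$ by continuity. Now let $\epsilon\to0$ and use Fatou's lemma. ∎

## 3. The Lax pair at regularity $H^{-1}$

In Sections 3–6, $q$ is the solution in Theorem 1. The symbols $m_\pm$, $\mu_\pm$ and $g_0=-1/(m_++m_-)$ refer to $q_0$.

**Lemma 7.** *Given $(t,x)$, put $L=1+|t|+|x|$ and $\theta=kx+4k^3t$. There are entire functions $u_1,u_2$ of $z$, real on $\mathbb R$, such that $\psi_\pm=u_1\pm m_\pm u_2$ satisfy*
$$g(x,z;q(t))=g_0\psi_+\psi_-\qquad(z\notin\mathbb R),\tag{6}$$
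$$|u_1|+|u_2|\le e^{CL}\qquad\text{on compact subsets of }\mathbb C,\tag{7}$$
$$\big|\log|\psi_\pm|\pm\operatorname{Im}\theta\big|\le C\sqrt L\qquad\text{on compact subsets of }\mathbb C\setminus\mathbb R.\tag{8}$$
*The constants depend only on the compact set and on a bound for $\|q_0\|_{H^{-1}}$.*

*Proof.* It suffices to treat Schwartz solutions. For general data, fix $(t,x)$, approximate, and extract limits of $u_1,u_2$ by (7) and Montel's theorem. All three statements survive, by (F1) and the continuity of $g$ and $m_\pm$.

Let $u_1,u_2$ solve (1) with $Y(0,0)=(1,0)^T$ and $(0,1)^T$, respectively. By (F3), $\psi_\pm$ are Weyl solutions at every time. Their Wronskian $\psi_+\psi_-'-\psi_+'\psi_-=1/g_0$ is constant in $(t,x)$. This proves (6).

*Proof of (7).* Every solution of (1) satisfies
$$\partial_t|\psi|^2=\partial_x\big(-4(|\psi|^2)''+12|\psi'|^2+6q|\psi|^2\big).\tag{9}$$
Hence $\mathcal N(t)=\int\chi|\psi|^2$ obeys $|\dot{\mathcal N}|\lesssim\|\psi\|_{H^1(-2,2)}^2$.

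Gronwall's inequality in (5) gives $|Y(t,x)|\le e^{C(1+|x-y|)}|Y(t,y)|$. For a real cutoff $\eta$ we also have
$$\|(\eta\psi)'\|_2^2+\langle q,|\eta\psi|^2\rangle=\operatorname{Re}z\,\|\eta\psi\|_2^2+\|\eta'\psi\|_2^2.$$
Together these imply
$$\|\psi\|_{H^1(-2,2)}\lesssim|Y(t,0)|\lesssim\|\psi\|_{H^1(-1/2,1/2)}\lesssim\|\psi\|_{L^2(-1,1)}.$$
Thus $\mathcal N\simeq|Y(t,0)|^2$ and $|\dot{\mathcal N}|\lesssim\mathcal N$. Gronwall's inequality in $t$, followed by the bound in $x$, gives (7).

*Proof of (8).* Put $h=\frac1g+2ik$ and $\Phi=\log|\psi_-/\psi_+|-2\operatorname{Im}\theta$. From (1) and (6),
$$\Phi(0,0)=0,\qquad\Phi_x=\operatorname{Re}h,\qquad\Phi_t=\operatorname{Re}(2q/g+4zh).$$
This is an integrated form of the conservation law for $1/g$ in [KV1]. By Lemma 5, $\Phi_x$ is bounded in $L^2$ and $\Phi_t$ is bounded in $H^{-1}$, uniformly in time.

Let $\chi_L$ be the multiple of $\chi(\cdot/L)$ with integral one. Then $\|\chi_L\|_{H^1}\lesssim L^{-1/2}$. So $\int\chi_L\Phi$ changes by $O(\sqrt L)$ between times $0$ and $t$. By Cauchy–Schwarz, at each time this average is within $O(\sqrt L)$ of every value of $\Phi$ on $[-L,L]$. Therefore $|\Phi(t,x)|\lesssim\sqrt L$.

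Since $\log|\psi_+\psi_-|=\log|g/g_0|=O(1)$, estimate (8) follows. ∎

## 4. Limit profiles are reflectionless

Let $t_n\to\infty$ and $y_n\in\mathbb R$. By Lemma 4, a subsequence of $q_n=q(t_n,\cdot+y_n)$ converges weakly in $H^s$ and strongly in $H^s_{\rm loc}$. We call its limit $p$ a *limit profile*.

By density of $C_c^\infty$, we have $(q_n-p)f\to0$ in $H^{-1}$ for every $f\in H^1$. The resolvent identity then gives, for nonreal $z$,
$$R(z;q_n)\to R(z;p)\quad\text{strongly as operators }H^{-1}\to H^1.\tag{10}$$
It follows that $\operatorname{spec}H_p\subset\Sigma$. The same identity now proves (10) for all $z\notin\Sigma$.

**Proposition 8.** *If $p$ is a limit profile and $x\in\mathbb R$, then $\operatorname{Re}g(x,\lambda+i0;p)=0$ for almost every $\lambda>0$.*

*Proof.* Replacing $y_n$ by $y_n+x$, we may assume $x=0$. Put $g_n(z)=g(y_n,z;q(t_n))$. By (10), $g_n\to g_\infty:=g(0,\cdot\,;p)$ in $\mathbb C_+$. Let $\psi_\pm^n$ and $L_n$ be given by Lemma 7 at $(t_n,y_n)$.

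Pass to a subsequence with $(y_n,t_n)/L_n\to(v,\tau)$, so that $|v|+|\tau|=1$. The function $\vartheta(z)=vz^{1/2}+4\tau z^{3/2}$ is holomorphic for $\operatorname{Re}z>0$, and $\vartheta'$ has at most one positive zero. It therefore suffices to prove the claim near any $\lambda_0>0$ with $\vartheta'(\lambda_0)\ne0$. We assume $\vartheta'(\lambda_0)>0$. In the other case, exchange the roles of $+$ and $-$.

Let $\Delta$ be the disc $|z-\lambda_0|<\lambda_0/2$, and let $D=\Delta\cap\mathbb C_+$. Its boundary consists of a diameter $I$ and a semicircle $\Gamma$. Let $\omega_z$ be harmonic measure for $D$, and fix $z_0\in D$. The Hardy space $\mathcal H^2(D)$ is defined by conformal mapping and is normed by $L^2(\omega_{z_0})$.

**Step 1: two boundary identities.** Since $u_1,u_2$ are real on $I$, almost everywhere on $I$ we have
$$\operatorname{Im}g_n=|g_0|^2\big(\mu_-|\psi_+^n|^2+\mu_+|\psi_-^n|^2\big),\tag{11}$$
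$$g_0\psi_-^n=\frac i{2\mu_+}\overline{\psi_+^n}+\varrho\,\psi_+^n,\qquad\varrho:=g_0+\frac1{2i\mu_+}.\tag{12}$$
Here $\mu_\pm>0$ almost everywhere, by Lemma 6. For (11), expand
$$g_n=-|g_0|^2(\bar m_++\bar m_-)(u_1+m_+u_2)(u_1-m_-u_2).$$
For (12), use $g_0\psi_-^n=g_0\psi_+^n+u_2$ and $\operatorname{Im}\psi_+^n=\mu_+u_2$. The coefficients in (12) do not depend on $n$.

**Step 2: extracting the oscillation.** Both $\psi_\pm^n$ belong to the Smirnov class of $D$. Their product $g_n/g_0$ is outer, so both are outer. We can thus factor $\psi_+^n=\Theta_nO_n$ into outer functions with
$$\log|\Theta_n(z)|=\int_\Gamma\log|\psi_+^n|\,d\omega_z,\qquad\log|O_n(z)|=\int_I\log|\psi_+^n|\,d\omega_z.$$
In particular, $|\Theta_n|=1$ on $I$ and $|O_n|=1$ on $\Gamma$.

By (3), (7) and $1/\psi_+^n=g_0\psi_-^n/g_n$,
$$\big|\log|\psi_+^n(\zeta)|\big|\le CL_n+C|\log\operatorname{Im}\zeta|\qquad(\zeta\in\Gamma).$$
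By (8) and dominated convergence, $L_n^{-1}\log|\psi_+^n|\to-\operatorname{Im}\vartheta$ in $L^1(\Gamma)$.

By reflection, $\log|\Theta_n|$ is the Poisson integral in $\Delta$ of the odd extension of $\log|\psi_+^n|$ from $\Gamma$. The function $\operatorname{Im}\vartheta$ is harmonic and odd under conjugation. Therefore $L_n^{-1}\log|\Theta_n|\to-\operatorname{Im}\vartheta$, with all derivatives, locally uniformly in $\Delta$.

Since $\vartheta'(\lambda_0)>0$, there is a smaller concentric half-disc $D'$, with diameter $I'$, such that for large $n$,
$$|\Theta_n(z)|\le e^{-cL_n\operatorname{Im}z}\qquad(z\in D').\tag{13}$$

**Step 3: compactness.** Put $P_n=g_n/O_n=\Theta_ng_0\psi_-^n$. By Lemma 6 there is an outer function $B$ on $D$ with
$$|B|^2=\min(1,|g_0|^2\mu_-,\mu_+)\ \text{ on }I,\qquad|B(\zeta)|=\operatorname{Im}\zeta\ \text{ on }\Gamma.$$
On $\Gamma$, the functions $BO_n$ and $BP_n$ are uniformly bounded, by (3). On $I$, identity (11) gives
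$$|BO_n|^2+|BP_n|^2\le\operatorname{Im}g_n.$$
Moreover, $\int_I\operatorname{Im}g_n\,d\omega_{z_0}\le\operatorname{Im}g_n(z_0)\le C$.

By Smirnov's theorem, $BO_n$ and $BP_n$ are bounded in $\mathcal H^2(D)$. Along a subsequence they converge weakly; write the limits as $BO$ and $BP$. Point evaluations are continuous, so $OP=g_\infty$ in $D$. Taking nontangential limits,
$$OP=g_\infty\quad\text{almost everywhere on }I.\tag{14}$$

Restriction maps $\mathcal H^2(D)$ boundedly into $\mathcal H^2(D')$, because harmonic majorants restrict. By (13), $\Theta_n^2BO_n$ is bounded in $\mathcal H^2(D')$ and tends to zero pointwise in $D'$. It therefore tends weakly to zero in $\mathcal H^2(D')$. Hence its boundary values tend weakly to zero in $L^2_{\rm loc}(I')$.

**Step 4: the limit.** Multiplying (12) by $B\Theta_n$ gives, on $I$,
$$BP_n=\frac{i}{2\mu_+}\frac B{\bar B}\,\overline{BO_n}+\varrho\,\Theta_n^2BO_n.$$
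Take weak $L^2$ limits on compact subsets of $I'$ on which $1/\mu_+$ and $\varrho$ are bounded. Such sets exhaust $I'$ up to a null set. We obtain $P=i\bar O/(2\mu_+)$ almost everywhere on $I'$. By (14),
$$g_\infty=\frac{i|O|^2}{2\mu_+}\quad\text{almost everywhere on }I',$$
which is purely imaginary. ∎

## 5. Proof of Theorem 1(a) and (b)

Let $p$ be a limit profile along $(t_n,y_n)$. Integrating (10) around $-\beta_j^2$ shows that the corresponding spectral projections converge strongly from $H^{-1}$ to $H^1$. This gives the following alternative.

**(A)** If $-\beta_j^2$ is an eigenvalue of $H_p$, then, after a choice of signs, $\phi_j(t_n,\cdot+y_n)$ converges in $H^1$ to its normalized eigenfunction. Otherwise $\phi_j(t_n,\cdot+y_n)\to0$ pointwise and boundedly.

**Lemma 9.** *If $-\beta_j^2$ is an eigenvalue of $H_p$, then $y_n/t_n\to4\beta_j^2$. In particular, $H_p$ has at most one negative eigenvalue.*

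*Proof.* Put $E=-\beta_j^2$. Translating the solution, we may assume $\phi_j(0,0)\ne0$. By (A), after a fixed shift of $y_n$ we may assume $|\phi_j(t_n,y_n)|\ge c>0$.

The function $g_0$ has a pole at $E$. So $m_++m_-=-1/g_0$ is holomorphic near $E$, real on the real axis there, and zero at $E$. The positive measures representing $m_\pm$ therefore vanish near $E$, and each $m_\pm$ is holomorphic there. In particular, $\psi_+^n(E)=\psi_-^n(E)$. Taking residues in (6),
$$\phi_j(t_n,y_n)^2=\phi_j(0,0)^2\,\psi_\pm^n(E)^2.$$
Thus $|\psi_\pm^n(E)|$ is bounded below.

Consider
$$U_n^\pm(z)=L_n^{-1}\big(\log|\psi_\pm^n(z)|\pm\operatorname{Im}(ky_n+4k^3t_n)\big).$$
These functions are subharmonic near a small closed disc centered at $E$. They are uniformly bounded above there by (7), and they tend to zero at nonreal points by (8). The submean inequality and Fatou's lemma give $\limsup U_n^\pm(E)\le0$.

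At $z=E$ we have $k=i\beta_j$, so the two signs together give
$$|y_n-4\beta_j^2t_n|=o(1+t_n+|y_n|).$$
This proves the first assertion. The second follows because $\operatorname{spec}H_p\subset\Sigma$ and the $\beta_j$ are distinct. ∎

**Lemma 10.** *Every limit profile is zero or a translate of some $Q_{\beta_j}$.*

*Proof.* As $\kappa\to\infty$,
$$2\kappa g(x,-\kappa^2;p)\to1\ \text{ pointwise},\qquad4\kappa^3\Big(g(\cdot,-\kappa^2;p)-\frac1{2\kappa}\Big)\to-p\ \text{ in }\mathcal D'(\mathbb R).\tag{15}$$
The first limit follows from $\|A_\kappa(p)\|_{\rm op}\to0$. For the second, take a real test function $f$. The resolvent expansion gives
$$\int f\Big(g-\frac1{2\kappa}\Big)=-\operatorname{tr}A_\kappa(f)A_\kappa(p)+O\big(\kappa^{-3}\|f\|_\infty[p]_\kappa^2\big).$$
Here $[p]_\kappa\to0$, and $4\kappa^3\operatorname{tr}A_\kappa(f)A_\kappa(p)\to\langle p,f\rangle$ by polarizing (F2).

A Herglotz function is determined up to a positive factor by its boundary argument. By Proposition 8, $g(x,\cdot\,;p)$ has argument $\pi/2$ almost everywhere on $(0,\infty)$. It is positive below the spectrum. If $H_p$ has no negative eigenvalue, (15) therefore gives $g=i/(2k)$ and then $p=0$.

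Otherwise $H_p$ has exactly one negative eigenvalue $-\beta^2$, where $\beta=\beta_j$. Let $\phi$ be its normalized eigenfunction. Since $g$ increases on $(-\beta^2,0)$, it is negative there precisely on an interval $(-\beta^2,\nu(x)-\beta^2)$, with $0\le\nu(x)\le\beta^2$. Hence
$$g(x,z;p)=\frac i{2k}\Big(1-\frac{\nu(x)}{z+\beta^2}\Big).$$
The residue at $-\beta^2$ gives $\nu=2\beta\phi^2$. Then (15) gives $p=-2\nu=-4\beta\phi^2$.

So $\phi\in H^1$ is a nonzero solution of $\phi''=\beta^2\phi-4\beta\phi^3$. Integrating this ODE gives $\phi^2=\frac\beta2\operatorname{sech}^2\beta(x-y)$ for some $y$. Thus $p=Q_\beta(\cdot-y)$. ∎

**The centers.** Let $\gamma_j$ be the distance from $-\beta_j^2$ to the rest of $\Sigma$. We claim that
$$\|(x-x_j)\phi_j\|_2\le\frac{2\|\phi_j'\|_2}{\gamma_j}\le C_j,\qquad\dot x_j=6\beta_j^2-6\|\phi_j'\|_2^2.\tag{16}$$

For Schwartz solutions, $(x-x_j)\phi_j$ is orthogonal to $\phi_j$, and $H_q+\beta_j^2$ maps it to $-2\phi_j'$. This gives the inequality. Identity (9) gives $\dot x_j=-12\|\phi_j'\|_2^2-6\int q\phi_j^2$, and the eigenvalue equation turns this into the stated formula.

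Under approximation by Schwartz solutions, the eigenfunctions converge in $H^1$ up to sign, locally uniformly in time. The uniform variance bound makes the centers converge too. So (16) holds in general, and $x_j\in C^1$.

**Proof of (a).** Let $p$ be a limit profile with $y_n=x_j(t_n)$. By (16), the second case of (A) is impossible. Lemma 10 gives $p=Q_{\beta_j}(\cdot-y)$. By (16) the first moments of the squared eigenfunctions converge, so $y=0$. Also $\|\phi_j'(t_n)\|_2^2\to\beta_j^2/3$, and hence $\dot x_j(t_n)\to4\beta_j^2$. Every sequence $t_n\to\infty$ has such a subsequence, so (a) follows. ∎

We also have
$$t_n\to\infty,\quad|y_n-x_j(t_n)|\to\infty\ \text{ for every }j\quad\Longrightarrow\quad q(t_n,\cdot+y_n)\to0\text{ in }H^s_{\rm loc}.\tag{17}$$
Indeed, (16) now excludes the first case of (A) for every $j$, so Lemma 10 leaves only the zero profile.

**Proof of (b).** Choose $(t_n,y_n)$ realizing the limit superior. Pass to a subsequence along which every $y_n-x_j(t_n)$ converges in $[-\infty,\infty]$. By (a), at most one of these limits is finite.

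By (a) and (17), $r_N(t_n,\cdot+y_n)$ converges in $H^s_{\rm loc}$, either to zero or to a translate of $Q_{\beta_j}$ with $j>N$. Since $\|Q_\beta\|_{H^s_{\rm ul}}\le C\beta^2$ for $\beta\le\beta_1$, part (b) follows. ∎

## 6. Proof of Theorem 1(c)

We use the Gardner transform, as in [AMV], and a Kato-type identity, as in [MM, BK]. Parts (a) and (b) take the place of smallness.

Fix $\kappa=\beta_1+1$. With $g=g(\cdot,-\kappa^2;q)$, define
$$w=\frac{g'+1}{2g}-\kappa=\frac{\psi_-'}{\psi_-}-\kappa,\qquad\text{so that}\qquad q=w'+2\kappa w+w^2.\tag{18}$$
Here $\psi_-$ is the solution at $z=-\kappa^2$ that decays at $-\infty$.

By Lemma 5, $q\mapsto w$ is continuous from $H^{-1}$ to $L^2$, and $w(t)$ is bounded in $L^2$. Since $w=(\partial+2\kappa)^{-1}(q-w^2)$ and $L^1\subset H^{-3/4}$, the family $w(t)$ is equicontinuous in $L^2$.

Let $W_j$ be the function (18) associated with $Q_{\beta_j}$. Along a sequence defining a limit profile, (10) and Lemma 5 show that the translates of $w$ converge weakly to the transform of that profile. Equicontinuity makes the convergence strong locally. Thus
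$$w(t,\cdot+x_j(t))\to W_j\quad\text{in }L^2_{\rm loc},$$
and $w(t_n,\cdot+y_n)\to0$ in $L^2_{\rm loc}$ in the situation of (17).

For Schwartz solutions, (1) gives $w_t=(-w''+6\kappa w^2+2w^3)'$. Hence
$$\partial_tw^2=\partial_x\big(-(w^2)''+e(w)\big),\qquad e(w)=3w'^2+V(w),\quad V(w)=8\kappa w^3+3w^4.\tag{19}$$
Applied to a soliton, this gives
$$\int e(W_j)\,dx=-4\beta_j^2\|W_j\|_2^2.\tag{20}$$
The negative part of $V$ satisfies $V_-(w)\le C\min(|w|^3,w^2)$.

If $N\ge1$, we may decrease $v$ so that $v<4\beta_N^2$. Choose $4\beta_{N+1}^2<v_1<v_2<v$. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,v_1]$ and $\zeta=1$ on $[v_2,\infty)$. Put
$$\mathcal E_T(\tau)=\int\zeta'(x/T)\,e(w(\tau T))\,dx\in[-C,+\infty].$$
For Schwartz solutions, (19) gives
$$\int\zeta(x/T)w(T)^2dx+\int_0^1\mathcal E_T(\tau)\,d\tau\le\int\zeta(x/T)w(0)^2dx+CT^{-2}.\tag{21}$$
The functional defining $\mathcal E_T$ is lower semicontinuous on $L^2$: its nonnegative terms are, and the term containing $V_-$ is continuous. By approximation and Fatou's lemma, (21) holds for our solution. Its right side tends to zero as $T\to\infty$.

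Fix $\tau\in(0,1]$ and put $t=\tau T$. Define
$$\Omega_R=\{x\ge v_1T:\ |x-x_j(t)|>R\text{ for all }j\le N\}.$$
We have $v_1T\ge v_1t$, and $v_1>4\beta_j^2$ for $j>N$. So (17) implies that $\epsilon_{R,T}:=\sup_{y\in\Omega_R}\|w(t)\|_{L^2(y-1,y+1)}$ satisfies
$$\lim_{R\to\infty}\limsup_{T\to\infty}\epsilon_{R,T}=0.$$

For $0<\delta<1$, let $w_\delta(x)$ be the average of $w(t)$ over $(x-\delta,x+\delta)$. Then $V_-(w)\lesssim|w_\delta|^3+|w-w_\delta|^2$, so
$$\int_{\Omega_R}V_-(w)\,dx\lesssim\delta^{-1/2}\epsilon_{R,T}+\|w-w_\delta\|_2^2.$$
By equicontinuity, the right side vanishes as $T\to\infty$, then $R\to\infty$, then $\delta\to0$.

On the window $|x-x_j(t)|\le R$, we have $\zeta'(x/T)\to\zeta'(4\beta_j^2\tau)$ uniformly. Lower semicontinuity on these $N$ windows, together with (20), now gives
$$\liminf_{T\to\infty}\mathcal E_T(\tau)\ge-\sum_{j\le N}4\beta_j^2\zeta'(4\beta_j^2\tau)\|W_j\|_2^2.$$
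Integrate in $\tau$ and apply Fatou's lemma in (21). Since $\zeta(4\beta_j^2)=1$ for $j\le N$,
$$\limsup_{T\to\infty}\int\zeta(x/T)w(T)^2dx\le\sum_{j\le N}\|W_j\|_2^2.$$

Put $Z=\sum_{j\le N}W_j(\cdot-x_j(T))$ and $\rho=w(T)-Z$. Both $\int\zeta(x/T)w(T)Z$ and $\int\zeta(x/T)Z^2$ converge to $\sum_{j\le N}\|W_j\|_2^2$. Hence $\int\zeta(x/T)\rho^2\to0$. By (18),
$$r_N(T)=\rho'+2\kappa\rho+\rho(w+Z)+\Big(Z^2-\sum_{j\le N}W_j(\cdot-x_j(T))^2\Big).$$
The last bracket tends to zero in $L^1\subset H^{-1}$.

Let $\eta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. We have shown that $\eta(\cdot-vT)r_N(T)\to0$ in $H^{-1}$. By Lemma 4 this family is bounded and equicontinuous in $H^s$, so it tends to zero in $H^s$. This completes the proof of Theorem 1. ∎

## 7. Lipschitz stability

We combine the variational functional of [KV2] with the removal and addition of solitons. The latter strategy was used for NLS in [MP, KT].

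Suppose $\inf\operatorname{spec}H_p>-\beta^2$. With $g=g(\cdot,-\beta^2;p)$, define
$$\Xi(x)=\int_y^x\frac{dx'}{2g(x')},\qquad h=\frac{g'+\tanh\Xi}{2g},\qquad\mathcal A(p,\beta,y)=p-2h'.$$
The Weyl solutions at $-\beta^2$ are $\sqrt g\,e^{\mp\Xi}$. So the positive solutions growing at both ends are exactly the positive multiples of $f=\sqrt g\cosh\Xi$, with $y\in\mathbb R$. For these, $h=f'/f$.

By (F4), $\mathcal A$ adds the eigenvalue $-\beta^2$ to a Schwartz potential without changing $|a|$. Moreover, every Schwartz $q$ with $J\ge1$ equals $\mathcal A(\mathcal Dq,\beta_1,y)$ for some $y$.

**Lemma 11.** *Let $-1\le s\le0$ and $c,M>0$. On the set where $\|p\|_{H^s}\le M$, $c\le\beta\le M$ and $H_p+\beta^2\ge c$, the map $(p,\beta)\mapsto\mathcal A(p,\beta,y)\in H^s$ is bounded and Lipschitz, uniformly in $y$.*

*Proof.* By translation invariance, take $y=0$. By Lemma 5, $\Xi(x)/x\ge c'>0$. For two parameter values at distance $\epsilon$, the functions $\Xi$ differ by at most $C\epsilon|x|$. The functions $\tanh\Xi$ therefore differ by at most $C\epsilon|x|e^{-c'|x|}$. Hence
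$$u:=h-\beta\tanh x=\frac{g'}{2g}+\Big(\frac1{2g}-\beta\Big)\tanh\Xi+\beta(\tanh\Xi-\tanh x)$$
is bounded and Lipschitz with values in $L^2$.

The Riccati equation $h'+h^2=p+\beta^2$ reads
$$u'=p-u^2-2\beta u\tanh x+(\beta^2-\beta)\operatorname{sech}^2x.$$
Since $L^1\subset H^{-3/4}$, the function $u$ is bounded and Lipschitz with values in $H^{\min(s+1,1/4)}$. If $s>-3/4$, use $H^{1/4}\subset L^4$ and the equation again to reach $H^{s+1}$. Finally, $\mathcal A=p-2u'-2\beta\operatorname{sech}^2x$. ∎

**Proof of Theorem 2.** By (F1), density and continuity of eigenvalues, it suffices to treat $q_0=Q+f$ with $Q\in\mathcal M$ and $f$ Schwartz and small in $H^s$. We prove the estimates with $d$ replaced by $\|f\|_{H^s}$. All constants below are uniform in $Q$.

*Step 1: eigenvalues.* The resolvents $R(z;Q)$ are uniformly bounded on small circles about the points $-b_j^2$. By Neumann series, the enclosed eigenvalues extend to bounded holomorphic functions on a complex $H^{-1}$-ball of fixed radius about $Q$. Cauchy's estimates give
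$$|\partial_\epsilon^m\beta_j(Q+\epsilon f)|\le C\|f\|_{H^{-1}}^m\qquad(|\epsilon|\le1,\ m=1,2,\ j\le N).\tag{22}$$
For real $|\epsilon|\le1$, we have $H_{Q+\epsilon f}\ge H_Q-C\|f\|_{H^{-1}}(H_Q+C)$ as forms. By min–max, $\beta_{N+1}^2\le C\|f\|_{H^{-1}}$, and the eigenvalues in (22) are the lowest $N$. This proves the spectral estimates in the theorem.

*Step 2: a conserved quantity of quadratic size.* For $\kappa\ge\kappa_0$, with $\kappa_0$ large, put
$$F_\kappa(q)=\alpha(\kappa;q)-\sum_{j\le N}G(\beta_j(q)/\kappa).$$
By (2), $\epsilon\mapsto F_\kappa(Q+\epsilon f)$ is nonnegative on $[-1,1]$ and vanishes at $0$. Its derivative therefore vanishes at $0$. Next,
$$\big|\partial_\epsilon^2\alpha(\kappa;Q+\epsilon f)\big|=\Big|\operatorname{tr}\big[(1+A_\kappa(Q+\epsilon f))^{-1}A_\kappa(f)\big]^2\Big|\le C\kappa^{-1}[f]_\kappa^2.$$
By (22) and $G'(y)=2y^2/(1-y^2)$,
$$|\partial_\epsilon^2G(\beta_j/\kappa)|\le C\kappa^{-3}\|f\|_{H^{-1}}^2\le C\kappa^{-1}[f]_\kappa^2.$$
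Taylor's formula gives $F_\kappa(q_0)\le C\kappa^{-1}[f]_\kappa^2$, uniformly in $\kappa\ge\kappa_0$.

*Step 3: removing the solitons.* Fix $t$ and put $p=\mathcal D^Nq(t)$. By (2), (F3) and (F4),
$$\alpha(\kappa;p)=F_\kappa(q(t))=F_\kappa(q_0).$$
The eigenvalues $\lambda_i$ of $A_\kappa(p)$ exceed $-1$, because $H_p+\kappa^2>0$. Hence
$$\alpha(\kappa;p)=\sum_i\big(\lambda_i-\log(1+\lambda_i)\big)\ge c\sum_i\min(\lambda_i^2,1).$$
The left side is small, so every $|\lambda_i|<1$. It follows that $[p]_\kappa\le C[f]_\kappa$ for all $\kappa\ge\kappa_0$.

This implies $\|p\|_{H^s}\le C\|f\|_{H^s}$. For $s=-1$, take $\kappa=\kappa_0$. For $-1<s<0$, use (4). For $s=0$, multiply by $2\kappa$ and let $\kappa\to\infty$.

*Step 4: restoring them.* For suitable $y_1,\dots,y_N$,
$$q(t)=\mathcal A(\cdots\mathcal A(p,\beta_N,y_N)\cdots,\beta_1,y_1).$$
Replace $p$ by $0$ and each $\beta_j$ by $b_j$, keeping the $y_j$. By (F3) and (F4), the result is some $\tilde Q\in\mathcal M$. Step 1 supplies uniform spectral gaps at each stage. Thus $N$ applications of Lemma 11 give
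$$\|q(t)-\tilde Q\|_{H^s}\le C\Big(\|p\|_{H^s}+\sum_{j\le N}|\beta_j-b_j|\Big)\le C\|f\|_{H^s}.$$
The last assertion of the theorem follows from Theorem 1(c). ∎

**Proof of Corollary 3.** We use the explicit multisoliton formulas [GGKM]. The elements of $\mathcal M$ are $U_y=-2(\log\tau_y)''$, $y\in\mathbb R^N$, where
$$\tau_y=\sum_{I\subset\{1,\dots,N\}}a_I\prod_{j\in I}X_j,\qquad X_j=e^{-2b_j(x-y_j)}.$$
The constants $a_I$ are positive. After shifting the parameters $y_j$, we may assume $a_{\{1,\dots,j\}}=1$ for $0\le j\le N$. The normalized eigenfunctions $\varphi_j$ of $H_{U_y}$ satisfy
$$\int_x^\infty\varphi_j^2=(2b_j)^{-1}\partial_{y_j}\log\tau_y.$$
Hence $\int_x^\infty\varphi_j^2\big/\int_{-\infty}^x\varphi_j^2\simeq X_j$. So $\varphi_j$ is concentrated near $y_j$, uniformly in $y$.

Suppose $\operatorname{gap}(y)$ is large. On the interval of points closest to $y_j$,
$$\tau_y=X_1\cdots X_{j-1}(1+X_j)(1+\mathrm{err}),$$
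where $\mathrm{err}$ and its first two derivatives are $O(\sum_{i\ne j}e^{-2b_i|x-y_i|})$. Therefore
$$\|U_y-S_y\|_2\le Ce^{-\gamma\operatorname{gap}(y)}.\tag{23}$$

Put $\varepsilon'=\varepsilon+e^{-\gamma\ell}$. By (23) and Theorem 2, there are $y(t)$, with $y(0)=y^0$, such that $\|q(t)-U_{y(t)}\|_{H^s}\le C\varepsilon'$. The corresponding eigenfunctions are $O(\varepsilon')$-close, up to sign. For $j\le N$ the constants in (16) are uniform, so $|x_j(t)-y_j(t)|\le C$.

As long as $\operatorname{gap}(x(t))\ge\ell/2$, (23) shows that $\sqrt{b_j/2}\operatorname{sech}b_j(\cdot-y_j(t))$ solves the $j$-th eigenvalue equation of $H_{q(t)}$ up to a small $H^{-1}$ error. By the spectral gap, it is $H^1$-close to $\pm\phi_j(t)$. Then (16) shows that $\dot x_j$ is close to $4b_j^2$, so every difference $x_j-x_{j+1}$ increases.

By continuity of the $x_j$, this persists for all $t\ge0$. Thus $\operatorname{gap}(y(t))\ge\ell-C$, and (23) completes the proof. ∎

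## References

- [AMV] M. A. Alejo, C. Muñoz, L. Vega, *The Gardner equation and the $L^2$-stability of the $N$-soliton solution of the Korteweg–de Vries equation*, Trans. Amer. Math. Soc. 365 (2013); arXiv:1012.5290.
- [BKV] R. Badreddine, R. Killip, M. Vişan, *Asymptotic stability of Benjamin–Ono multisolitons in $L^2(\mathbb R)$*, arXiv:2606.12951.
- [BK] T. Buckmaster, H. Koch, *The Korteweg–de Vries equation at $H^{-1}$ regularity*, Ann. Inst. H. Poincaré C 32 (2015).
- [DK] P. Deift, R. Killip, *On the absolutely continuous spectrum of one-dimensional Schrödinger operators with square summable potentials*, Comm. Math. Phys. 203 (1999).
- [DT] P. Deift, E. Trubowitz, *Inverse scattering on the line*, Comm. Pure Appl. Math. 32 (1979).
- [DVZ] P. Deift, S. Venakides, X. Zhou, *The collisionless shock region for the long-time behavior of solutions of the KdV equation*, Comm. Pure Appl. Math. 47 (1994).
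- [Du] P. Duren, *Theory of $H^p$ Spaces*, Academic Press, 1970.
- [E] J. Eckhardt, *Long-time asymptotics for the Korteweg–de Vries equation with integrable reflectionless initial data*, arXiv:2311.01878.
- [EGNT] J. Eckhardt, F. Gesztesy, R. Nichols, G. Teschl, *Weyl–Titchmarsh theory for Sturm–Liouville operators with distributional potentials*, Opuscula Math. 33 (2013).
- [ES] W. Eckhaus, P. Schuur, *The emergence of solitons of the Korteweg–de Vries equation from arbitrary initial conditions*, Math. Methods Appl. Sci. 5 (1983).
- [GGKM] C. Gardner, J. Greene, M. Kruskal, R. Miura, *Korteweg–de Vries equation and generalizations VI*, Comm. Pure Appl. Math. 27 (1974).
- [GGM] L. Gassot, P. Gérard, P. D. Miller, *A proof of the soliton resolution conjecture for the Benjamin–Ono equation*, arXiv:2601.10488.
- [GT] K. Grunert, G. Teschl, *Long-time asymptotics for the Korteweg–de Vries equation via nonlinear steepest descent*, Math. Phys. Anal. Geom. 12 (2009).
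- [KV1] R. Killip, M. Vişan, *KdV is well-posed in $H^{-1}$*, Ann. of Math. 190 (2019).
- [KV2] R. Killip, M. Vişan, *Orbital stability of KdV multisolitons in $H^{-1}$*, Comm. Math. Phys. 389 (2022); arXiv:2009.06746.
- [KVZ] R. Killip, M. Vişan, X. Zhang, *Low regularity conservation laws for integrable PDE*, Geom. Funct. Anal. 28 (2018).
- [KT] H. Koch, D. Tataru, *Multisolitons for the cubic NLS in 1-d and their stability*, Publ. Math. IHÉS (2024).
- [Ko] S. Kotani, *On limit set of KdV flow: an extension of Remling theorem*, arXiv:1304.6785.
- [MM] Y. Martel, F. Merle, *Asymptotic stability of solitons of the subcritical gKdV equations revisited*, Nonlinearity 18 (2005).
- [MMT] Y. Martel, F. Merle, T.-P. Tsai, *Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations*, Comm. Math. Phys. 231 (2002).
- [MV] F. Merle, L. Vega, *$L^2$ stability of solitons for KdV equation*, Int. Math. Res. Not. (2003).
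- [MP] T. Mizumachi, D. Pelinovsky, *Bäcklund transformation and $L^2$-stability of NLS solitons*, Int. Math. Res. Not. (2012).
- [PT] H.-Y. Pan, S.-F. Tian, preprints on soliton resolution for the Benjamin–Ono equation, arXiv:2605.25327 and arXiv:2610.38198.
- [R1] C. Remling, *The absolutely continuous spectrum of one-dimensional Schrödinger operators*, Math. Phys. Anal. Geom. 10 (2007).
- [R2] C. Remling, *Generalized reflection coefficients*, arXiv:1406.1481.
- [Ry] A. Rybkin, *Regularized perturbation determinants and KdV conservation laws for irregular initial profiles*, Oper. Theory Adv. Appl. 203 (2010).
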